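# Differential transcendence of the generating series of powers, primes and divisor sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of P. and S. Chowla that $\sum q^{n^k}$ satisfies no algebraic differential equation when $k\ge3$. Rescalings of this series near $q=1$ converge to a Dirichlet series with exponents $m^{k/(k-1)}$, to which a theorem of Ostrowski applies. Variants of the method classify all polynomial exponents, solve Zudilin's problem on the algebraic independence of $q$-zeta values as functions, and prove Pak's conjecture on the generating series of the primes.

## 1. Introduction

A holomorphic function or formal series $f$ is *D-algebraic* if $Q(z,f,f',\dots,f^{(r)})=0$ for some nonzero complex polynomial $Q$. Otherwise it is *D-transcendental*.

### Powers

Jacobi [J] proved that $\sum q^{n^2}$ is D-algebraic. P. and S. Chowla [CC, II] conjectured that $\sum q^{n^k}$ is D-transcendental for every $k\ge3$. Pak [Pa, §2.1] lists the case $k=3$ among problems "unapproachable with existing tools".

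The best previous results known to me are gap theorems. Grönwall and Ostrowski (see [O, §5]) treat exponents with $\limsup\lambda_{n+1}/\lambda_n=\infty$. Lipshitz and Rubel [LR] reach suitably regular exponents growing roughly like $\exp((\log n)^{1+\varepsilon})$. These theorems do not apply to exponents of polynomial growth.

**Theorem 1.** *Let $P$ be a nonconstant polynomial with $P(\mathbb Z_{\ge0})\subset\mathbb Z_{\ge0}$. Then $\sum_{n\ge0}q^{P(n)}$ is D-algebraic if and only if $\deg P=1$, or $P=ax^2+bx+c$ with $a\ne0$ and $b/a\in\mathbb Z$. In particular, $\sum q^{n^k}$ is D-transcendental for all $k\ge3$.*

For $\deg P\ge3$ this is a case of the next theorem, which also covers $\sum q^{\lfloor n^\kappa\rfloor}$.

**Theorem 2.** *Let $\kappa>3/2$ and $\kappa\ne2$. Let $P(x)$ be a finite real linear combination of real powers of $x$, with leading term $ax^\kappa$, $a>0$. If the integers $\lambda_n\ge0$ satisfy $\lambda_n=P(n)+o(n^{\kappa-3/2})$, then $\sum q^{\lambda_n}$ is D-transcendental.*

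### Divisor sums

Put $\zeta_q(k)=\sum_{n\ge1}\sigma_{k-1}(n)q^n$. For even $k$ this is D-algebraic by Ramanujan's equations, and $\zeta_q(2),\zeta_q(4),\zeta_q(6)$ are algebraically independent over $\mathbb C(q)$ by Mahler [M].

For odd $k$, D-transcendence was conjectured in [CC, I]. Zudilin [Z, Problem 2] asked for a proof that $\zeta_q(2),\zeta_q(4),\zeta_q(6)$ and all the odd $\zeta_q(k)$ are algebraically independent over $\mathbb C(q)$. Pupyrev [Pu] proved linear independence and partial results on algebraic independence.

**Theorem 3.** *The series $\zeta_q(1),\zeta_q(3),\zeta_q(5),\dots$ and all their derivatives are algebraically independent over $\mathbb C(q)$.*

Such independence persists after adjoining D-algebraic functions, so Theorem 3 and Mahler's theorem solve Zudilin's problem. It also follows that MacMahon's plane partition function $\prod(1-q^n)^{-n}$ is D-transcendental, since its logarithmic derivative is $\zeta_q(3)/q$.

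### Primes

Let $p_n$ be the $n$th prime. The series $\sum\pi(n)q^n$ and $\sum p_nq^n$ are known to satisfy no *linear* differential equation over $\mathbb C(q)$; see Flajolet, Gerhold and Salvy [FGS]. Pak [Pa, §2.1] conjectured the following.

**Theorem 4.** *The series $\sum\pi(n)q^n$ and $\sum p_nq^n$ are D-transcendental.*

### Method

Ostrowski's idea is to linearize a minimal equation and show that a new small term has nothing to cancel against. For our series this gives no obstruction at $q=0$, so we work at the unit circle.

In §3 we apply his theorem after van der Corput's transformation of exponential sums. In §4 we apply his Wronskian construction at all roots of unity at once. In §5 we use his linearization directly, on a doubly exponential term.

Throughout, $e(x)=e^{2\pi ix}$.

## 2. Tools from Ostrowski

D-algebraic functions are closed under field operations, differentiation and composition [O, §5].

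A tuple $f=(f_1,\dots,f_s)$ is *D-dependent* if $z$ and the $f_i^{(j)}$ satisfy a nonzero polynomial relation. By additivity of differential transcendence degree [K, Ch. II], D-dependence is unaffected by substituting $q=e^{-t}$, by replacing the $f_i$ with derivatives, or by allowing D-algebraic coefficients.

**Ostrowski's theorem** [O, Theorem 1]. *Let $\mu_1<\mu_2<\cdots\to\infty$ and $c_m\ne0$. If $\sum c_me^{-\mu_mz}$ converges absolutely in a half-plane and is D-algebraic, then the $\mu_m$ generate a finitely generated additive group.*

Say that $f$ has *complexity at most $d$* if it satisfies a nonzero relation of order and total degree at most $d$. Complexity is unchanged by $f_i(z)\mapsto c_if_i(az+b)$ with $ac_i\ne0$. The next lemma adapts the Wronskian argument of [O, §6].

**Lemma 5.** *Given $s$ and $d$, there is a nonzero polynomial $W$ in the variables $y_i^{(j)}$, with constant coefficients, such that $W(f)=0$ if and only if $f$ has complexity at most $d$. Here $f$ is an $s$-tuple of holomorphic functions on a connected open set, or of formal Laurent series.*

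*In particular, locally uniform limits preserve a bound on complexity.*

*Proof.* Let $M_1,\dots,M_k$ be the monomials of degree at most $d$ in $z$ and the $y_i^{(j)}$ with $j\le d$. Let $W$ be their Wronskian with respect to the total derivative. Then $W(f)=0$ exactly when the $M_l(f)$ are linearly dependent over $\mathbb C$.

Translation of $z$ acts on the span of the $M_l$ by a constant unipotent matrix. Hence $W$ does not involve $z$.

Choose $k$ points in the space of variables $(z,y_i^{(j)})$, with distinct $z$-coordinates, at which the matrix of values of the $M_l$ is invertible. Hermite interpolation gives a tuple $f$ of polynomials with these jets. The $M_l(f)$ are then linearly independent, so $W\ne0$. ∎

## 3. Proof of Theorem 2

Fix $n_0\ge1$ such that $P^{(j)}(x)\asymp x^{\kappa-j}$ for $x\ge n_0$ and $j=0,1,2$, and $\lambda_n\asymp n^\kappa$ for $n\ge n_0$. Suppose the series is D-algebraic. Then so is
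$$F(t)=\sum_{n\ge n_0}\lambda_ne^{-t\lambda_n}.$$
For integers $N\ge1$ and $\Re z>0$, put $h_N(v)=ve^{-zv}e(Nv/\kappa)$ and
$$F_N(z)=\frac1{aN^{\kappa+1/2}}\,F\Big(\frac{z-2\pi iN/\kappa}{aN^\kappa}\Big)=N^{-1/2}\sum_{n\ge n_0}h_N\Big(\frac{\lambda_n}{aN^\kappa}\Big).$$
All the $F_N$ have the same complexity as $F$. We find a subsequential limit. The estimates below are uniform for $z$ in a compact subset of $\Re z>0$, and $c$ denotes positive constants.

**Step 1: replacing $\lambda_n$ by $P(n)$.** Write $|\lambda_n-P(n)|=\varepsilon_nn^{\kappa-3/2}$ and $u=n/N$. We have $|h_N'(v)|\ll N(1+v)e^{-cv}$ for $v\ge0$. So the replacement changes $F_N$ by
$$\ll\frac1N\sum_n\varepsilon_n\,u^{\kappa-3/2}(1+u^\kappa)e^{-cu^\kappa}.$$
This tends to $0$ because $\varepsilon_n\to0$.

**Step 2: a uniform dyadic bound.** Put $P_N(u)=P(Nu)/(aN^\kappa)$. Choose $\chi\in C_c^\infty((1/2,2))$ with $\sum_{U\in2^{\mathbb Z}}\chi(u/U)=1$ for $u>0$. Then $F_N=\sum_US_{N,U}+o(1)$, where
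$$S_{N,U}=N^{-1/2}\sum_{n\ge n_0}A_{N,U}(n/N)\,e\big(NP_N(n/N)/\kappa\big),$$
$$A_{N,U}(u)=\chi(u/U)P_N(u)e^{-zP_N(u)}.$$
This sum vanishes unless $2UN>n_0$.

Van der Corput's estimate [GK, Theorem 2.2] states that if a real function $\phi$ has $\phi''\asymp\Lambda$ on an interval $I$, then
$$\sum_{n\in I}e(\phi(n))\ll(|I|+1)\Lambda^{1/2}+\Lambda^{-1/2}.$$
In our sum, $|I|+1\ll UN$ and $\Lambda=U^{\kappa-2}/N$. On the range of summation, the supremum and total variation of $A_{N,U}$ are $O(U^\kappa e^{-cU^\kappa})$. Partial summation gives
$$|S_{N,U}|\ll(U^{3\kappa/2}+U^{1+\kappa/2})e^{-cU^\kappa}.\tag{1}$$
This bound is independent of $N$ and summable over $U\in2^{\mathbb Z}$.

**Step 3: the limit.** Fix $U$. For large $N$, Poisson summation gives
$$S_{N,U}=\sum_{m\in\mathbb Z}N^{1/2}\int A_{N,U}(u)\,e(N\phi_{N,m}(u))\,du,\qquad\phi_{N,m}(u)=\frac{P_N(u)}\kappa-mu.$$
On compact subsets of $(0,\infty)$, $P_N(u)\to u^\kappa$ with all derivatives.

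For $m\le0$, and for $m$ larger than some $m_0(U)$, we have $|\phi_{N,m}'|\gg_U1+|m|$ on the support of $A_{N,U}$. Two integrations by parts bound the total of these terms by $O_U(N^{-3/2})$.

For fixed $m\ge1$, the limiting phase is strictly convex and has the nondegenerate critical point $u_m=m^{1/(\kappa-1)}$. So $\phi_{N,m}$ has a critical point $u_{N,m}\to u_m$. The stationary phase formula [H, Theorem 7.7.5] is uniform for these smoothly convergent phases and amplitudes. It evaluates the $m$th term as
$$e\big(N\phi_{N,m}(u_{N,m})+\tfrac18\big)\,\frac{\chi(u_m/U)\,u_m^\kappa e^{-zu_m^\kappa}}{\sqrt{(\kappa-1)u_m^{\kappa-2}}}+o(1).$$

The first factor has modulus $1$ and is independent of $U$ and $z$. By a diagonal argument, pass to a subsequence on which it converges for every $m$, with limit $\omega_m$. By (1) we may sum over $U$. Thus, locally uniformly in $\Re z>0$,
$$F_N(z)\longrightarrow\frac1{\sqrt{\kappa-1}}\sum_{m\ge1}\omega_m\,u_m^{1+\kappa/2}\,e^{-m^\beta z},\qquad\beta=\frac\kappa{\kappa-1},\quad|\omega_m|=1.$$

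**Step 4: the contradiction.** By Lemma 5 the limit is D-algebraic. By Ostrowski's theorem, the additive group generated by the $m^\beta$ is finitely generated. This group is a subring of $\mathbb R$, so it lies in a number field.

Our hypotheses give $\beta\in(1,3)\setminus\{2\}$. If $\beta$ is rational, its denominator $s$ exceeds $1$, and the field contains $p^{1/s}$ for every prime $p$. Then every prime ramifies in it, which is impossible.

If $\beta$ is irrational, the six exponentials theorem [L, Ch. II] implies that one of $2^\beta,3^\beta,5^\beta$ is transcendental. This is again a contradiction. ∎

## 4. Expansions at roots of unity

**Lemma 6.** *Let $f$ have complexity at most $d$. Suppose that, as $t\to0^+$, there are termwise differentiable asymptotic expansions $f_i\sim s_i+H_i$, where $H_i\in\mathbb C[[t]]$ and $s_i$ is a polynomial of degree at most $d$ in $t^{-1/2}$ and $\log t$. Then the complexity of $H$ is bounded in terms of $d$.*

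*Proof.* The expansions satisfy the relation $Q$ of $f$ in $\mathbb C((t^{1/2}))[\log t]$. After multiplication by a bounded power of $t$, the nonzero expression $Q(t,y+s)$ takes the form
$$\sum_{\epsilon\in\{0,1\}}\sum_kt^{\epsilon/2}(\log t)^kQ_{\epsilon,k}(t,y),$$
where the $Q_{\epsilon,k}$ are differential polynomials of bounded order and degree. The elements $t^{\epsilon/2}(\log t)^k$ are linearly independent over $\mathbb C((t))$. So every $Q_{\epsilon,k}$ vanishes at $H$, and at least one of them is nonzero. ∎

The expansions below come from the standard Mellin method, as in [LZ]: one moves the contour in $\frac1{2\pi i}\int\Gamma(s)D(s)t^{-s}ds$ to the left. Our functions $D$ are built from Hurwitz zeta functions and have polynomial growth in vertical strips. This justifies the expansions and their termwise differentiation.

We also use Hurwitz's formula, for $j\ge1$ and $0<x\le1$:
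$$\zeta(-j,x)=-\frac{\overline B_{j+1}(x)}{j+1}=j!\sum_{m\ne0}\frac{e(mx)}{(2\pi im)^{j+1}}.\tag{2}$$
Here $\overline B_j$ is the periodic Bernoulli function.

### 4.1 Proof of Theorem 1

Degree $1$ gives a rational function, and degree at least $3$ is covered by Theorem 2.

In degree $2$, put $\alpha=b/(2a)\in\mathbb Q$. The series is D-algebraic exactly when $\sum_{n\ge0}e^{-t(n+\alpha)^2}$ is. Shifting $\alpha$ by an integer changes only finitely many terms, so assume $\alpha=r/M\in(0,1]$. If $2\alpha\in\mathbb Z$, Jacobi's theorem gives D-algebraicity.

Suppose that $2\alpha\notin\mathbb Z$ and that
$$F(t)=\sum_{n>0,\ n\equiv r\ (M)}e^{-tn^2}$$
is D-algebraic. Take a prime $p\equiv1\pmod{2M}$ and an integer $h$ prime to $p$. Set $K=Mp$ and $C(n)=\mathbf 1_{n\equiv r\,(M)}\,e(hn^2/p)$. Let
$$L(s)=\sum_{n\ge1}C(n)n^{-s}=K^{-s}\sum_{\nu=1}^KC(\nu)\zeta(s,\nu/K).$$
The Mellin method with $D(s)=L(2s-2)$ gives
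$$-F'(t-2\pi ih/p)\sim\text{const}\cdot t^{-3/2}+H(t),\qquad H(t)=\sum_{j\ge0}L(-2j-2)\frac{(-t)^j}{j!}.$$

Write $\nu\equiv rp+M\mu\pmod K$, with $\mu$ running modulo $p$, and complete the square. This gives
$$\sum_{\nu=1}^KC(\nu)e(m\nu/K)=G\,e(m\alpha+m^2x).$$
Here $G\ne0$ is a quadratic Gauss sum independent of $m$, and $x=k/p$ with $4hM^2k\equiv-1\pmod p$. By (2), for $j\ge1$,
$$L(-2j)=\gamma_jGK^{2j}Y_j(x),\qquad Y_j(x)=\sum_{m\ge1}\frac{\sin(2\pi m\alpha)}{m^{2j+1}}\,e(m^2x),$$
where $\gamma_j\ne0$ depends only on $j$.

By Lemmas 5 and 6, all the series $G^{-1}K^{-2}H(t/K^2)$ satisfy one equation with constant coefficients, independent of $h$ and $p$. Setting $t=0$ gives a nonzero polynomial relation
$$Q(Y_1(x),\dots,Y_J(x))=0.$$
It holds for a dense set of $x$, hence for all real $x$.

Choose such a relation of minimal degree. Let $l$ be the least index occurring in it, and enlarge $J$ so that $J>l$. By minimality, $\partial Q/\partial Y_l$ is nonzero at some $x_0$. Near $x_0$, the implicit function theorem expresses $Y_l$ as a holomorphic function of $Y_{l+1},\dots,Y_J$. Since $Y_{j+1}'=2\pi iY_j$, these last functions solve an analytic first-order system. Hence $Y_J$ is real analytic near $x_0$.

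Now $Y_J$ is the continuous boundary value of $\sum\sin(2\pi m\alpha)m^{-2J-1}q^{m^2}$. That series therefore continues across an arc of the unit circle. Its radius of convergence is $1$, since $2\alpha\notin\mathbb Z$. This contradicts Fabry's gap theorem, by which the unit circle is its natural boundary. ∎

### 4.2 Proof of Theorem 3

Let $a$ range over a finite set of even integers $a\ge0$, and put $F_a(t)=\sum\sigma_a(n)e^{-nt}$. Suppose that the tuple $(F_a'')$ is D-dependent.

For coprime $h,c$ with $c\ge1$, consider the Estermann function
$$D_a(s)=\sum_{n\ge1}\frac{\sigma_a(n)e(nh/c)}{n^s}=c^{a-2s}\sum_{\mu,\nu=1}^ce(\mu\nu h/c)\,\zeta(s-a,\mu/c)\,\zeta(s,\nu/c).$$
The expansion of $F_a''(t-2\pi ih/c)$ is a linear combination of $t^{-3}$, $t^{-3}\log t$ and $t^{-a-3}$, plus
$$H_a(t)=\sum_{j\ge0}D_a(-j-2)\frac{(-t)^j}{j!}.$$

Let $h\bar h\equiv1\pmod c$ and $x=-\bar h/c$. Then
$$\sum_{\mu,\nu=1}^ce\big((\mu\nu h+l\mu+m\nu)/c\big)=c\,e(lmx).$$
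Insert (2) for both Hurwitz factors, with summation variables $l$ and $m$, and sum over $m$. Since $a$ is even, the terms $l$ and $-l$ are equal. For $j\ge1$ we obtain
$$D_a(-j)=\gamma_{a,j}\,c^{a+2j+1}X_{a,j}(x),\qquad X_{a,j}(x)=\sum_{l\ge1}\frac{\overline B_{j+1}(lx)}{l^{a+j+1}},$$
where $\gamma_{a,j}\ne0$ depends only on $a$ and $j$. The functions $X_{a,1}$ are continuous, and $X_{a,j}'=(j+1)X_{a,j-1}$ for $j\ge2$.

Apply Lemmas 5 and 6 to the tuples $(c^{-a-5}H_a(t/c^2))_a$ and set $t=0$. This gives a nonzero polynomial relation $Q$ among the $X_{a,j}$ with $j\ge2$. It holds for all rational $x$, hence for all real $x$.

Choose such a $Q$ of minimal degree, and let $k\ge2$ be the least second index occurring in it. The $C^1$ functions
$$Q_a(x)=\frac{\partial Q}{\partial X_{a,k}}(X(x))$$
are not all identically zero, by minimality. Differentiating the relation $k-1$ times expresses $\sum_aQ_aX_{a,1}$ as a polynomial in the $X_{a,j}$ with $j\ge2$. So this sum is $C^1$.

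Write
$$\Delta_\varepsilon X(r)=\frac{X(r+\varepsilon)-2X(r)+X(r-\varepsilon)}\varepsilon.$$
If $\varphi$ is $C^1$ and $X$ is continuous, then $\Delta_\varepsilon(\varphi X)(r)=\varphi(r)\Delta_\varepsilon X(r)+o(1)$. Hence
$$\sum_aQ_a(r)\,\Delta_\varepsilon X_{a,1}(r)\to0\qquad(\varepsilon\to0^+).\tag{3}$$

Let $r$ be rational with denominator $c$. Recall that $\overline B_2(y)=y^2-|y|+1/6$ for $|y|\le1$. For $l\le1/(c\varepsilon)$, the second difference of $\overline B_2$ at $lr$ with step $l\varepsilon$ is therefore $2l^2\varepsilon^2-2l\varepsilon\mathbf 1_{c\mid l}$. For larger $l$ it is $O(1)$. Thus
$$\Delta_\varepsilon X_{a,1}(r)=\sum_{l\le1/(c\varepsilon)}\big(2\varepsilon l^{-a}-2l^{-a-1}\mathbf 1_{c\mid l}\big)+O_{a,c}(\varepsilon^a).$$
This tends to $-\infty$ if $a=0$, and to $-2\zeta(a+1)c^{-a-1}$ if $a\ge2$.

By (3), $Q_0$ (if present) vanishes at every rational, and
$$\sum_{a\ge2}\zeta(a+1)c^{-a}Q_a(r)=0.$$
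Take the least $a$ with $Q_a\not\equiv0$, and a point $x_0$ with $Q_a(x_0)\ne0$. Multiply the last identity by $c^a$ and let $r\to x_0$ with $c\to\infty$. We get $Q_a(x_0)=0$, a contradiction. ∎

## 5. Proof of Theorem 4

The only arithmetic input is the prime number theorem in the form
$$\pi(y)=\operatorname{li}(y)+O_A\big(y(\log y)^{-A}\big)\quad\text{for every }A.\tag{4}$$
From it we obtain a formal series $\widehat g\in\mathbb C[[1/w]]$ for each generating function. We then prove that $\widehat g$ is D-transcendental. This suffices by the next lemma.

**Lemma 7.** *Let $f$ be bounded and holomorphic on $\{\Re w>w_0,\ |\Im w|<1\}$, with $f\sim\widehat g$ along the positive real axis. If $f$ is D-algebraic, so is $\widehat g$.*

*Proof.* Every derivative of $f$ is bounded on a real half-line. Let $u=O(w^{-A})$ be $f$ minus a partial sum of $\widehat g$. Landau's inequality $\|u'\|_\infty^2\ll\|u\|_\infty\|u''\|_\infty$ on $[w,\infty)$ gives $u'=O(w^{-A/2})$. Since $A$ is arbitrary, $f'\sim\widehat g\,'$, and the same follows inductively for higher derivatives. So the constant-coefficient equation for $f$ given by Lemma 5 passes to $\widehat g$. ∎

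### 5.1 A criterion

A *tower* is a family $(g_T)_{T\ge1}$ with the following properties, for some $B,c>0$:

- $g_T$ is holomorphic on $|w|>BT$ and bounded there, uniformly in $T$.
- $g_{T'}-g_T=O(e^{-cT})$ on $|w|>BT'$, uniformly for $T'\ge T$.

Sums, products and derivatives of towers are towers, after enlarging $B$.

Write $g_T=\sum_{n\ge0}a_n(T)w^{-n}$. Cauchy's estimates give $a_n(T)\ll(BT)^n$ and $a_n(T')-a_n(T)\ll e^{-cT}(BT')^n$. Telescoping in unit steps shows that $a_n(T)$ has a limit $a_n$. For $n\le cT/2$ it gives
$$|a_n(T)-a_n|\ll\sum_{k\ge0}e^{-c(T+k)}\big(B(T+k+1)\big)^n\ll e^{-cT}(2BT)^n.\tag{5}$$
We call $\widehat g=\sum a_nw^{-n}$ the series of the tower. Its formation respects sums, products and derivatives.

A holomorphic function $g$ *follows* the tower on $\Omega$ if, for some $0<\epsilon<1/B$ and $c'>0$,
$$g(w)=g_{\epsilon|w|}(w)+O(e^{-c'|w|})\qquad(w\to\infty\text{ in }\Omega).$$
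This property is independent of the choice of $\epsilon$ and is preserved by sums and products. By Cauchy's estimates it is also preserved by differentiation, at any fixed positive distance from $\partial\Omega$.

The next lemma is a form of the Watson–Nevanlinna uniqueness principle.

**Lemma 8.** *If $g$ follows the tower on $\Omega$, then $g\sim\widehat g$ there. If also $\widehat g=0$ and $\Omega=\{\Im w>b\}$, then $g=0$.*

*Proof.* For $|w|\ge4BT$ and $k\le cT/2$, estimate (5) gives, uniformly,
$$g_T(w)=\sum_{n<k}a_nw^{-n}+O\big(e^{-cT}+(BT/|w|)^k\big).$$
For the first claim, take $T=|w|^{1/2}$ and $k$ fixed but arbitrary, and use $g_{\epsilon|w|}-g_T=O(e^{-cT})$.

For the second, take $T=\epsilon|w|$ with $\epsilon$ small, and $k=\lfloor cT/2\rfloor$. Then $g=O(e^{-c''|w|})$ on $\Im w\ge b+1$ for some $c''>0$. A nonzero bounded holomorphic function on this half-plane satisfies
$$\int_{\mathbb R}\frac{\log|g(x+i(b+1))|}{1+x^2}\,dx>-\infty.$$
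So $g=0$. ∎

**Proposition 9.** *Let $g$ be holomorphic on a connected open set containing a half-plane $\{\Im w>b\}$ and a half-strip $\Sigma=\{\Re w<-w_0,\ |\Im w-\theta|<1\}$. Assume:*

*(a) $g$ follows a tower on the half-plane.*

*(b) On $\Sigma$ we have $g=h+e^\psi$, where $h$ follows the same tower, $\psi$ is holomorphic, and*
$$\psi(w)=i\lambda w^me^{i\theta-w}(1+o(1)),\qquad\lambda\in\mathbb R\setminus\{0\},\quad m\in\{0,1\}.$$

*Then the series $\widehat g$ of the tower is D-transcendental.*

*Proof.* Suppose not. Choose a constant-coefficient equation $Q(\widehat g)=0$ of minimal total degree, and let $r$ be its order. Put $S=\partial Q/\partial y^{(r)}$. By minimality $S(\widehat g)\ne0$. Let its leading term be a multiple of $w^{-s}$.

By Lemma 8, $Q(g)=0$ on a half-plane, and hence on $\Sigma$ by continuation.

On the narrower half-strip $|\Im w-\theta|\le1/2$, Cauchy's estimates give $\psi^{(j)}=(-1)^j\psi\,(1+o(1))$. Therefore
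$$(e^\psi)^{(j)}=(-\psi)^je^\psi(1+o(1)).$$
On the cross-section $\Re w=-n$ we have $|\psi|\asymp n^me^n$. At its two endpoints, $\Re\psi$ has opposite signs and absolute value $\asymp|\psi|$. So for large $n$ the intermediate value theorem gives a point $w_n$ on it at which
$$\delta_n=(e^\psi)^{(r)}(w_n)\quad\text{satisfies}\quad|\delta_n|=n^{-s-1}.$$
The derivatives of $e^\psi$ of order less than $r$ are $O(e^{-n})$ at $w_n$, and the derivatives of $h$ are bounded. Taylor's formula gives
$$0=Q(g)(w_n)=Q(h)(w_n)+S(h)(w_n)\,\delta_n+O(n^{-2s-2}).$$
By Lemma 8, the first term on the right is $O(n^{-A})$ for every $A$, and the second has modulus $\asymp n^{-2s-1}$. This is a contradiction. ∎

Below, $\rho(v)=\exp(v-e^v)$, so that $\int_{\mathbb R}\rho=1$.

### 5.2 The series $\sum\pi(n)q^n$

This series equals $(1-q)^{-1}\sum_pq^p$. It therefore suffices to treat
$$f(w)=t\sum_pe^{-pt},\qquad t=e^{-w}.$$
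For $|\Im w|<1$ we have $|f|\le|t|/\Re t\le1/\cos1$.

The functions
$$g_T(w)=\int_{-T}^T\frac{\rho(v)}{w+v}\,dv$$
form a tower with $B=2$.

Let $w\to+\infty$ and $T=w/4$. Primes outside $[e^{w-T},e^{w+T}]$ contribute $O(e^{-T})$ to $f$. For the others, use (4), partial summation and the substitution $y=e^{w+v}$. This gives $f(w)=g_T(w)+O_A(w^{-A})$, so $f\sim\widehat g$.

The integral $\int_{\mathbb R}\rho(v)(w+v)^{-1}dv$ defines a function $g$ in the upper half-plane and a function $h$ in the lower half-plane. Both follow the tower where $|\Im w|>1/2$. Moving the contour shows that $g$ extends to an entire function, with
$$g(w)=h(w)-2\pi i\,\rho(-w)\qquad(\Im w<0).$$
Proposition 9 applies with $\psi=-e^{-w}-w+\log(-2\pi i)$, $\theta=-\pi/2$, $\lambda=-1$ and $m=0$. By Lemma 7, $f$ is D-transcendental.

### 5.3 The series $\sum p_nq^n$

Summation by parts gives
$$(e^t-1)\sum_{n\ge1}p_ne^{-nt}=\int_0^\infty e^{-t\pi(y)}dy=:J(t).$$
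It therefore suffices to treat
$$f(w)=e^{-w}J(t)=\int_{\mathbb R}\exp\big(v-t\,\pi(e^{w+v})\big)\,dv,\qquad t=we^{-w}.$$

**The tower.** Put
$$\Phi_T(v)=\int_{-T}^v\frac{we^s}{w+s}\,ds,\qquad g_T(w)=\int_{-T}^T\exp\big(v-\Phi_T(v)\big)\,dv.$$
For $|w|>2T$ and $|v|\le T$,
$$\Re\Phi_T(v)\ge\tfrac23(e^v-e^{-T}),\qquad|\Phi_T(v)|\le2e^v.\tag{6}$$
Also $\Phi_{T'}-\Phi_T=O(e^{-T})$ for $T'\ge T$ and $|w|>2T'$. So $(g_T)$ is a tower. Its series $\widehat g=1+a_1/w+\cdots$ has real coefficients.

Let $w\to+\infty$ and $T=w/4$. For $|v|\le T$, (4) gives
$$t\,\pi(e^{w+v})=\Phi_T(v)+O_A\big((1+e^v)w^{-A}\big).$$
For $v>T$ it gives $t\,\pi(e^{w+v})\gg e^{v/2}$. The range $v<-T$ contributes at most $e^{-T}$ to $f$. With (6), we obtain $f(w)=g_T(w)+O_A(w^{-A})$, so $f\sim\widehat g$.

If $\Re w$ is large and $|\Im w|<1$, then $|\arg t|\le1$. Hence $\Re t=w'e^{-w'}$ for a real $w'=\Re w+O(1)$. Since $|J(t)|\le J(\Re t)$, the function $f$ is bounded in this half-strip.

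By Lemma 7, it remains to construct a function $g$ satisfying Proposition 9.

**The exponential integral.** For $u\notin[0,\infty)$ put
$$R(u)=\int_0^\infty\frac{e^{-s}}{u-s}\,ds,\qquad E(u)=e^uR(u).$$
Then $E'(u)=e^u/u$, and
$$uR(u)=1+\int_0^\infty\frac{se^{-s}}{u-s}\,ds.$$
So $uR(u)\to1$ as $u\to\infty$ at distance at least $1$ from $[0,\infty)$.

For $\Im u>0$, both $R(u)$ and $uR(u)$ have negative imaginary part. Define $\xi(u)=u+\log R(u)$, with the principal logarithm. Then
$$\Im u-\pi<\Im\xi(u)<\Im u.$$
The derivative $\xi'=1/(uR)$ has positive imaginary part, so $\xi$ is injective on the convex set $\Im u>0$.

Also $\xi(u)=u-\log u+o(1)$ as $u\to\infty$ in $\Im u\ge1$. Hence compact subsets of $\{\Im\xi>1\}$ have compact preimages. The image of $\xi$ meets this half-plane in a nonempty open and closed set, and so contains it. We obtain a holomorphic inverse $V$ with
$$E(V(\xi))=e^\xi,\qquad\Im V(\xi)>\Im\xi,\qquad V(\xi)=O(|\xi|)\qquad(\Im\xi>1).\tag{7}$$
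As $s\to\pm\infty$ through real values, $\Re V(\xi+s)\to\pm\infty$. As $s\to+\infty$, $\Im V(\xi+s)\to\Im\xi$.

**The function $g$.** Let $E_+$ and $E_-$ be the continuations of $E$ to $\mathbb C\setminus(-\infty,0]$ from the upper and lower half-planes. Then $E_+=E_--2\pi i$. Moreover $E_\pm(u)\sim e^u/u$ as $\Re u\to+\infty$ in any horizontal strip.

For $L\in\mathbb C$ and $t=e^{-L}$, define
$$J_+(L)=\int_\Gamma\exp\big(u-tE_+(u)\big)\,du,\qquad J_-(L)=\overline{J_+(\bar L)}.$$
The path $\Gamma$ lies in the slit plane and has bounded imaginary part. It starts at $\Re u=-\infty$ above the slit, and ends at $\Re u=+\infty$ with $\limsup|\Im u-\Im L|<\pi/2$.

The integrand decays exponentially at the left end and doubly exponentially at the right end. By Cauchy's theorem, $J_+$ is independent of the path and is entire.

If $\Im L>1$, we may use the path $u=V(L+v)$, $v\in\mathbb R$. On it $tE(u)=e^v$ and $te^u\,du=ue^v\,dv$, so
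$$tJ_+(L)=\int_{\mathbb R}V(L+v)\rho(v)\,dv.\tag{8}$$

For $0<\arg w<2\pi$, set $L=w-\log w$, so that again $t=we^{-w}$. Define
$$g(w)=e^{-w}J_+(L).$$
We verify Proposition 9 with $b=5$, $\theta=0$ and $w_0$ large. From now on $|w|$ is large and $T=|w|/4$.

**A common estimate.** Let $\Im w>5$ or $w\in\Sigma$. Then $|w+s|\ge1$ for all real $s\le T$. Consequently
$$tE(w+v)=\int_{-\infty}^v\frac{we^s}{w+s}\,ds$$
is $O(|w|e^{-T})$ for $v\le-T$, and equals $\Phi_T(v)+O(|w|e^{-T})$ for $|v|\le T$. Integrating along the horizontal ray that ends at $w+T$, we get
$$e^{-w}\int_{-\infty+i\Im w}^{w+T}\exp\big(u-tE(u)\big)\,du=g_T(w)+O(|w|e^{-T}).\tag{9}$$

**Condition (a).** Let $\Im w>5$. Put $\xi_0=\xi(w+T)$ and $\tau=tE(w+T)=e^{\xi_0-L}$. Then $\Im\xi_0>1$ and $\xi_0=O(|w|)$. By (6), $\Re\tau\ge e^T/2$ and $|\tau|\le3e^T$.

The number $\Im(\xi_0-L)=\arg R(w+T)+\arg w$ lies in $(-\pi,\pi)$. Since $\Re\tau>0$, it lies in $(-\pi/2,\pi/2)$. So we may take $\Gamma$ to be the ray in (9), followed by $u=V(\xi_0+s)$ for $s\ge0$. By (7), the second part contributes
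$$\frac1w\int_0^\infty V(\xi_0+s)\,\tau e^s\exp(-\tau e^s)\,ds\ll\exp(-e^T/4)$$
to $g(w)$. With (9), this proves (a).

**Condition (b).** On $\Sigma$ we have $\Re t<0$, so the integrand of $J_+$ is bounded near $u=0$. Deform $\Gamma$ to run along the upper edge of the slit to $0$, return along the lower edge, and then cross the lower half-plane from left to right. Since $E_+=E_--2\pi i$, this gives
$$J_+(L)=J_0+e^{2\pi it}\big(J_-(L)-J_0\big),\qquad J_0=\int_{-\infty}^0\exp\big(u-tE(u)\big)\,du.\tag{10}$$

We claim that $h=e^{-w}J_0$ follows the tower on $\Sigma$. Integrate along the ray in (9), then vertically to the real axis, then along that axis to $0$.

On the vertical piece, $u=w+T-iy$ with $|y|<1$, and $tE(u)=e^{T-iy}(4/3+o(1))$. Hence $\Re(tE(u))\ge e^T/2$. This bound persists on the real piece, where $E$ is negative and decreasing. The two pieces contribute $O(|w|e^{|w|}\exp(-e^T/2))$ to $h$. With (9), this proves the claim.

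By Lemma 8, $tJ_0=wh(w)=w+a_1+o(1)$, with $a_1$ real. On the other hand, $\Im L=\Im w-\pi+o(1)<-1$. Applying (7) and (8) at $\bar L$ gives
$$\Im\big(tJ_-(L)\big)<\Im L,\qquad tJ_-(L)=O(|w|).$$
So $Z=t(J_-(L)-J_0)$ satisfies $\Im Z\le-3$ and $Z=O(|w|)$. It therefore has a holomorphic logarithm on $\Sigma$ of size $O(\log|w|)$.

By (10), $g=h+e^\psi$ with
$$\psi=2\pi i\,we^{-w}+\log Z-\log w.$$
This is (b), with $\lambda=2\pi$ and $m=1$. Proposition 9 and Lemma 7 complete the proof of Theorem 4. ∎
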